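\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage,hyperref}
\usepackage{algpseudocode,algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The Bit Complexity of Finite-Sum Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many bits of information about $L$-smooth convex functions $f_1,\dots,f_n$ on $\R^d$ are needed to minimize their $\mu$-strongly convex average. A method may repeatedly choose one function and learn an arbitrary bit about it. Equivalently, $n\ge2$ machines of unlimited computing power hold one function each and communicate. With $\kappa=L/\mu$, we prove that accuracy $\epsilon\le1/\kappa$ costs $\Theta(d\sqrt{n\kappa}\log(1/\epsilon))$ bits, provided that $\kappa/n$ exceeds an absolute constant and $d$ is polynomially large in $1/\epsilon$. The lower bound holds for least squares and for all randomized protocols, with no restriction on the content of the messages or the number of rounds. To our knowledge, no bound growing polynomially with $\kappa$ was known in this generality, even for two machines. It follows that coordinate steps, sketching and local computation cannot improve on quantized accelerated variance reduction by more than a constant factor in the worst case. The proof rests on a balance law for the Fisher information carried by the messages.
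\end{abstract}

\section{Introduction}

Our subject is the amount of information needed to solve the finite-sum problem
\begin{equation}\label{eq:main}
\min_{x\in\R^d} f(x)\equiv\frac1n\sum_{i=1}^n f_i(x).
\end{equation}
The S2CD method of Kone\v{c}n\'y, Qu and Richt\'arik \cite{s2cd} bases each stochastic step on partial derivatives of one function $f_i$, in place of its gradient. The steps become cheaper, but more of them are needed, and that paper leaves the net gain dependent on the problem. The same trade-off arises in federated learning, where the functions live on different machines and messages are compressed \cite{federated}. We study its most general form: if a step may extract \emph{any} bit about \emph{any} one function, how many bits does \eqref{eq:main} require?

\paragraph{Assumptions.} Each $f_i$ is convex with an $L$-Lipschitz gradient, $f$ is $\mu$-strongly convex with minimizer $x_*$, and $\kappa:=L/\mu$. Counting bits requires a bound on the scale of the data, so we also assume that $\|x_*\|\le R$ and $\|\nabla f_i(0)\|\le LR$ for all $i$. Such instances are called \emph{admissible}. A method \emph{solves} \eqref{eq:main} if, on every admissible instance, its output $\hat x$ satisfies
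\begin{equation}\label{eq:goal}
\Prob\left(\|\hat x-x_*\|^2\le\epsilon R^2\right)\ge 2/3 .
\end{equation}
Measuring the error in function values changes $\epsilon$ by a factor $O(\kappa)$. By rescaling, we take $L=1$ and $R=2$ throughout.

\paragraph{Context.} When gradients $\nabla f_i$ are counted, the complexity of \eqref{eq:main} is understood. For $\kappa\ge n$, accelerated variance reduction uses $O(\sqrt{n\kappa}\log(1/\epsilon))$ of them \cite{lanzhou,katyusha}, and this is optimal in high dimension \cite{lanzhou,ws}. Lower bounds are also known for a single function under other oracles, such as matrix--vector products \cite{simchowitz,bhsw,dem} and, for deterministic methods, function values \cite{wu}. Each of these results concerns a particular oracle.

Tsitsiklis and Luo \cite{tl} initiated the study of arbitrary messages in 1987. For two machines they proved a lower bound of $\Omega(d\log(1/\epsilon))$ bits, and nearly matched it when the condition number is a constant. Korhonen and Alistarh \cite{ka} extended the lower bound to $n$ machines with point-to-point links, obtaining $nd$ times a logarithm. Neither bound explains why ill-conditioned problems should be expensive. Bounds quadratic in $d$ are known for exact solutions of linear systems \cite{vww} and for algorithms making a single pass over the data \cite{dks}; see also \cite{ghadiri}. The random subspaces used in \cite{dks} are close to our hard instance.

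Polynomial dependence on $\kappa$ has been proved for restricted classes of methods. The bounds of \cite{as,scaman} on the number of rounds assume that iterates stay in prescribed linear spans. He, Huang and Yuan \cite{hhy} obtained tight rates for methods of this kind whose messages pass through a worst-case unbiased compressor. These arguments leave open whether a better choice of messages could remove most of the dependence on $\kappa$.

\paragraph{Main result.} We show that it cannot. For ill-conditioned problems in high dimension, the number of bits needed to solve \eqref{eq:main} is
\[
\Theta\left(d\sqrt{n\kappa}\,\log(1/\epsilon)\right).
\]
Our contribution is the lower bound. The upper bound is a variant of loopless Katyusha \cite{loopless} and ADIANA \cite{adiana}, which we analyze in order to account for every bit.

The lower bound draws on several earlier ideas. We use the product structure of transcripts as in \cite{bjks}, the Fisher information of a transcript as in \cite{bho}, and a noisy side observation to remove large correlations as in \cite{eldan,eam}. Our key lemma was suggested by the state evolution of vector approximate message passing \cite{vamp}. That theory describes one algorithm, whereas the lemma constrains all protocols.

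\paragraph{Outline.} Section~\ref{sec:model} defines protocols and presents the optimal one. Section~\ref{sec:result} introduces the hard instance and states the key lemma and the main theorem. These are proved in Sections~\ref{sec:lemma} and~\ref{sec:proof}, respectively.

\section{Communication Model and Algorithm}\label{sec:model}

Machine $i$ knows $f_i$, and all machines see a blackboard and a common random seed. A \emph{protocol} proceeds one bit at a time. The seed and the current board determine who speaks. The speaker appends a bit, which is any measurable function of its input, the board and the seed. The output $\hat x$ is determined by the final board and the seed. The \emph{cost} is the largest number of bits ever written.

The model includes the following special cases.
\begin{itemize}
\item A serial method whose oracle returns $b$ bits about one function is a protocol costing $b$ bits per call. The answer may be a partial derivative in finite precision, as in an implementation of S2CD, or part of a gradient, a Hessian or a proximal point. Oracles returning exact real numbers are not covered.
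\item A distributed method, with or without a server, is a protocol of no greater cost. It may use any compression scheme and any amount of local computation.
\item For $n=2$ we obtain a randomized version of the model of \cite{tl}.
\end{itemize}

Algorithm~\ref{alg} uses the following randomized rounding $\cQ$, in the style of \cite{qsgd}. Given $v\in\R^d$, let $j\ge0$ be the least integer with $r:=2^j\epsilon^2\ge\|v\|$. Round each coordinate, without bias, to one of the two nearest multiples of $r/(4\sqrt d)$. Then
\begin{equation}\label{eq:quant}
\Exp\,\cQ(v)=v,\qquad \Exp\|\cQ(v)-v\|^2\le r^2/64\le\|v\|^2/16+\epsilon^4 .
\end{equation}
The absolute values of the $d$ resulting integers sum to at most $5d$. Writing them and $j$ in unary therefore takes $O(d+j)$ bits.

\begin{algorithm}[h]
\begin{algorithmic}
\State \textbf{parameters:} $\lambda=\frac14\sqrt{n/\kappa}$; number of steps $N$
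\State Initialize the public vectors: $y=z=w=h_1=\dots=h_n=0$
\For{$N$ steps}
\State $x\gets\lambda z+\frac12w+(\frac12-\lambda)y$
\State A uniformly random machine $i$ writes $q=\cQ(\nabla f_i(x)-h_i)$; set $g\gets q+\frac1n\sum_jh_j$
\State $z^+\gets(25\lambda z+\mu x-g)/(25\lambda+\mu)$, \quad $y^+\gets x+\lambda(z^+-z)$
\State With probability $1/n$: set $w\gets y$; each machine $j$ writes $\cQ(\nabla f_j(y)-h_j)$, which is added to $h_j$
\State $y\gets y^+$, \quad $z\gets z^+$
\EndFor
\State \textbf{output} $\hat x=y$
\end{algorithmic}
\caption{Quantized accelerated variance reduction}\label{alg}
\end{algorithm}

\section{Complexity Result}\label{sec:result}

We work in the regime
\begin{equation}\label{eq:regime}
n\ge2,\qquad An\le\kappa\le1/\epsilon,\qquad d\ge\epsilon^{-100},
\end{equation}
where $A$ is a sufficiently large absolute constant. Constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute and do not depend on $A$. In particular, a quantity that is $O(\epsilon)$ may be assumed small.

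The hard instance is a slightly overdetermined least squares problem. Put
\[
m:=\left\lceil\left(1+9\sqrt{n/\kappa}\right)d/n\right\rceil,\qquad \beta:=m/d,\qquad\alpha:=1-\beta,\qquad\gamma:=n\beta-1,\qquad\sigma:=\epsilon^2 .
\]
Then $9\sqrt{n/\kappa}\le\gamma\le10\sqrt{n/\kappa}$ and $\alpha\ge1/3$. Draw $\theta,\xi_1,\dots,\xi_n\sim N(0,I/d)$ and uniformly random orthogonal projections $P_1,\dots,P_n$ of rank $m$, all independently. Machine $i$ receives
\begin{equation}\label{eq:instance}
f_i(x)=\tfrac12\|P_ix-b_i\|^2,\qquad b_i:=P_i(\theta+\sigma\xi_i).
\end{equation}
The centered matrix $T_i:=P_i-\beta I$ has eigenvalues $\alpha$ and $-\beta$, so
\begin{equation}\label{eq:T}
\Exp T_i=0,\qquad \tr T_i=0,\qquad \|T_i\|\le1,\qquad T_i^2=\alpha\beta I+(\alpha-\beta)T_i .
\end{equation}

Consider a deterministic protocol that always writes exactly $C$ bits. Let $\Pi_t$ be its first $t$ bits, and let $\cF_t$ be the $\sigma$-algebra generated by $\Pi_t$ \emph{and} $\theta$. Set $\Xi_0:=-\theta$ and $\Xi_i:=\xi_i/\sigma$ for $i\ge1$, and define
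\[
S_i(t):=\Exp[\Xi_i\mid\cF_t],\qquad S(t):=\sum_{i=0}^nS_i(t),\qquad F(t):=\|S(t)\|^2 .
\]
Up to a factor $d$, the vector $S(t)$ is the gradient of the log-posterior density of $\theta$ given $\Pi_t$, and $S_i(t)$ is the part contributed by machine $i$. Thus $F(t)$ measures the Fisher information on the board. We write $S_{-i}:=S-S_i$ and $\Xi_{-i}:=\sum_{j\ne i}\Xi_j$, where the sum includes $j=0$. Finally, for $i\ge1$ let
\[
V_i(t):=\Exp\left[\|T_iS_{-i}(t)+\alpha S_i(t)\|^2\;\middle|\;\cF_t\right]\ \ge0 .
\]
For two real processes, $X\approx Y$ means that $\Exp\max_{0\le t\le C}|X(t)-Y(t)|=O(\epsilon^6)$. We use the same notation for single random variables.

\begin{lemma}[Balance law]\label{lem:main}
If $C\le\epsilon^{90}d^2$ and the output always satisfies $\|\hat x\|\le2$, then
\begin{align}
F&\approx1+\textstyle\sum_{i=1}^n\|S_i\|^2,\label{eq:add}\\
\|S_i\|^2&\approx\beta F-V_i/\alpha\qquad(i=1,\dots,n),\label{eq:share}\\
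\ip{S(C)}{\hat x-\theta}&\approx1.\label{eq:out}
\end{align}
\end{lemma}

By \eqref{eq:out}, an accurate output forces $F(C)$ to be of order at least $1/\epsilon$. By \eqref{eq:share}, no machine can supply more than a fraction $\beta$ of $F$, and these fractions add up to only $1+\gamma$. So $F$ cannot grow by more than a factor $1+O(\gamma)$ until most machines have spoken again. We shall prove that on average each of them must then disclose the action of $P_i$ in a new direction, at a price of $\Omega(d)$ bits.

\begin{theorem}[Bit complexity]\label{thm:main}
Assume \eqref{eq:regime}.
\begin{enumerate}
\item[(i)] Every protocol that solves \eqref{eq:main} has cost $\Omega(d\sqrt{n\kappa}\log(1/\epsilon))$.
\item[(ii)] If its cost is at most $\epsilon^{90}d^2$, then in some run on an admissible instance the speaker changes $\Omega(\sqrt{n\kappa}\log(1/\epsilon))$ times.
\item[(iii)] Algorithm~\ref{alg}, with a suitable $N$ and a cap on the number of bits, solves \eqref{eq:main} at cost $O(d\sqrt{n\kappa}\log(1/\epsilon))$.
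\end{enumerate}
Parts (i) and (ii) hold even if \eqref{eq:goal} is required only for admissible instances of the form \eqref{eq:instance}.
\end{theorem}

\begin{corollary}\label{cor}
Assume \eqref{eq:regime}, and consider any oracle that returns $b\le\epsilon^{92}d^2$ bits about one function per call. Every randomized method that solves \eqref{eq:main} with this oracle makes
\[
\Omega\left(\max\{1,d/b\}\,\sqrt{n\kappa}\,\log(1/\epsilon)\right)
\]
calls in the worst case.
\end{corollary}

The term $d/b$ comes from (i). For the other term, either there are more than $\epsilon^{-2}\ge\sqrt{n\kappa}\log(1/\epsilon)$ calls, or (ii) applies.

The corollary settles the worst case of the trade-off behind S2CD, in terms of $L$ and $\mu$. Making the answers $k$ times shorter than $d$ bits makes $\Omega(k)$ times more steps necessary. Making them much longer does not reduce the order of the number of steps.

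For $n=2$, part (i) gives $\Theta(d\sqrt\kappa\log(1/\epsilon))$ bits in the model of Tsitsiklis and Luo. Taking $\kappa=1/\epsilon=d^{1/100}$ shows that convex minimization to inverse polynomial accuracy needs $d^{1+\Omega(1)}$ bits. Part (ii) recovers the bound of order $\sqrt\kappa\log(1/\epsilon)$ on the number of rounds from \cite{as}, with a limit on the total communication in place of the span assumption.

Some lower bound on $d$ is necessary, since for quadratics the machines can simply write their rounded matrices. We have not optimized the exponent $100$, and we do not determine the complexity in lower dimensions.

\section{Proof of Lemma~\ref{lem:main}}\label{sec:lemma}

We prove a stronger statement, involving extra observations that exist only in the analysis. Let $N_1,\dots,N_n\sim N(0,I/d)$ be independent of each other and of the instance. For numbers $s_i\in[0,1]$ to be chosen, put
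\[
\eta_i:=\sqrt{s_i}\,\xi_i+N_i,\qquad \Xi_i':=(\xi_i-\sqrt{s_i}N_i)/\sigma .
\]
These two Gaussian vectors are independent, and $\xi_i=(\sigma\Xi_i'+\sqrt{s_i}\eta_i)/(1+s_i)$. Let $\cF^i_t$ be generated by $\cF_t$ and $\eta_i$, and define
\begin{gather*}
S_i'(t):=\Exp[\Xi_i'\mid\cF_t^i],\qquad\Sigma_i(t):=\Cov(\Xi_i'\mid\cF^i_t),\qquad D_i(t):=\Exp[T_i\mid\cF^i_t],\\
r_i(t):=T_iS_{-i}(t)+\alpha S_i'(t),\qquad V_i'(t):=\Exp[\|r_i(t)\|^2\mid\cF_t^i].
\end{gather*}
Let $\mathcal T$ be any family of at most $2/\epsilon$ stopping times of $(\cF_t)$ that contains the constant time $C$. Besides the lemma, we show that the $s_i$ can be chosen so that
\begin{align}
\textstyle\sum_i\Exp\|D_i(C)\|_F^2&=O(C/d),\label{eq:info}\\
\Exp\|\Sigma_i(\tau)\|_F^2&=O(\epsilon^{-9}/d)\qquad(\tau\in\mathcal T),\label{eq:pin}\\
\|S_i'\|^2&\approx\|S_i\|^2+(V_i-V_i')/\alpha^2.\label{eq:fine}
\end{align}
Here $\|\cdot\|_F$ is the Frobenius norm. Put $\Lambda:=2n/\sigma^2\le2\epsilon^{-5}$. Any sum of distinct $\Xi_j$, possibly with $\Xi_i'$ in place of $\Xi_i$, is an isotropic Gaussian vector with mean squared norm at most $\Lambda$.

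\paragraph{STEP 1.} We begin with the product structure. For each string $\pi$, the event $\{\Pi_t=\pi\}$ has the form $\bigcap_j\{(P_j,b_j)\in A_j^\pi\}$, and appending a bit changes only the speaker's set. Given $\theta$, the triples $(P_j,\xi_j,N_j)$ are independent. Hence they remain independent given $\cF_t$, and also given $\cF_t^i$. Conditioning on $\eta_i$ does not affect the triples with $j\ne i$. The same holds at stopping times of $(\cF_t)$.

In particular, $S_j$ changes only when machine $j$ speaks, and $S_{-i}(t)=\Exp[\Xi_{-i}\mid\cF^i_t]$. Also $S_i(t)=\Exp[S_i'(t)\mid\cF_t]$, because $N_i$ is independent of $\cF_C$.

By conditional independence, the difference of the two sides of \eqref{eq:add} is the martingale
\[
\Exp\Big[\|\theta\|^2-1+2\sum_{0\le j<l\le n}\ip{\Xi_j}{\Xi_l}\;\Big|\;\cF_t\Big].
\]
The variable inside has second moment $O(\Lambda^2/d)$, so Doob's $L^2$ inequality gives \eqref{eq:add}. The same argument, applied to $\ip{\Xi_i}{\Xi_{-i}}$ and $\ip{\Xi'_i}{\Xi_{-i}}$, gives
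\begin{equation}\label{eq:orth}
\ip{S_i}{S_{-i}}\approx0,\qquad\ip{S_i'}{S_{-i}}\approx0 .
\end{equation}

\paragraph{STEP 2.} Next we prove \eqref{eq:info}, for any choice of the $s_i$. We use concentration on the rotation group \cite[Chapter 5]{meckes}: if $U$ is uniform on $SO(d)$ and $g$ is $a$-Lipschitz in the Frobenius norm, then $\log\Exp e^{g(U)-\Exp g(U)}=O(a^2/d)$.

For a fixed projection $P$ and a matrix $M$, the function $U\mapsto\ip{M}{UPU^\top}$ is $2\|M\|_F$-Lipschitz. Hence $\log\Exp e^{\ip{M}{T_i}}\le c_0\|M\|_F^2/d$ for an absolute constant $c_0$. Let $J_i$ be the relative entropy of the law of $P_i$ given $\cF_C^i$ with respect to the uniform law. The Donsker--Varadhan inequality yields
\[
\ip{M}{D_i(C)}\le J_i+c_0\|M\|_F^2/d\qquad\text{for all }M .
\]
Optimizing over $M$, we get $\|D_i(C)\|_F^2\le4c_0J_i/d$.

In terms of mutual information, $\Exp J_i=I(P_i;\Pi_C\mid\theta,\eta_i)\le I(P_i,\eta_i;\Pi_C\mid\theta)$. The pairs $(P_i,\eta_i)$ are independent given $\theta$. So these informations sum to at most the entropy of $\Pi_C$, which is at most $C\log2$. This proves \eqref{eq:info}.

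\paragraph{STEP 3.} We now choose $s_i$, using a standard fact from stochastic localization \cite{eldan,eam}. If $X$ is a square-integrable random vector, $Z$ is any random variable, and $N\sim N(0,I)$ is independent of $(X,Z)$, then
\[
\int_0^\infty\Exp\|\Cov(X\mid Z,\sqrt sX+N)\|_F^2\,ds\le\Exp\|X\|^2 .
\]
(This is It\^o's isometry for the posterior mean of $X$, whose diffusion matrix is the posterior covariance.)

Apply it with $X=\sqrt d\,\xi_i$ and $Z=(\theta,\Pi_\tau)$, and sum over $\tau\in\mathcal T$. We find $s_i\in[0,1]$ such that $\sum_\tau\Exp\|\Cov(\xi_i\mid\cF^i_\tau)\|_F^2\le2/(\epsilon d)$. Since $\Sigma_i(\tau)=(1+s_i)^2\sigma^{-2}\Cov(\xi_i\mid\cF^i_\tau)$, this gives \eqref{eq:pin}.

\paragraph{STEP 4.} This is the main step. We show that the martingale
\[
\zeta(t):=D_i(t)S_{-i}(t)+\alpha S_i'(t)=\Exp[T_i\Xi_{-i}+\alpha\Xi_i'\mid\cF^i_t]
\]
is small. The equality holds by Step 1. Throughout this step $t=C$, and we drop it from the notation.

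Put $\theta_j:=\theta+\sigma\xi_j$. The transcript is a function of the pairs $(P_j,\theta_j)$. Given the projections, the density of $(\theta,\theta_1,\dots,\theta_n,\eta_i)$ is proportional to
\begin{equation}\label{eq:density}
\exp\Big(-\frac d2\Big[\|\theta\|^2+\sum_j\frac{\|\theta_j-\theta\|^2}{\sigma^2}+\Big\|\eta_i-\sqrt{s_i}\,\frac{\theta_i-\theta}{\sigma}\Big\|^2\Big]\Big).
\end{equation}
Its logarithmic gradient in $\theta$ is $d(\Xi_{-i}+\Xi_i')$. All derivatives below are in $\theta$, with $\eta_i$ and the pairs $(P_j,\theta_j)$ held fixed. Gaussian integration by parts gives
\begin{equation}\label{eq:stein}
\Exp\ip{\Xi_{-i}+\Xi_i'}{\phi}=-\tfrac1d\,\Exp\dv\phi
\end{equation}
for vector fields $\phi$ that are smooth in $\theta$, with $\phi$ and $\nabla\phi$ square-integrable.

Given $\cF^i_C$, the density of $(P_j,\theta_j)$ is proportional to the factors of \eqref{eq:density} that contain $\theta_j$, times an indicator that does not depend on $\theta$. This is an exponential family in $\theta$, so its moments are smooth in $\theta$. Differentiating under the integral gives
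\begin{gather}
\nabla S_j=d\Cov(\Xi_j\mid\cF_C)-\sigma^{-2}I\quad(j\ge1),\qquad\nabla S_i'=d\,\Sigma_i-(1+s_i)\sigma^{-2}I,\label{eq:hess}\\
\partial_lD_i=d\,\Exp[(\Xi_i'-S_i')_l\,T_i\mid\cF^i_C]\qquad(l=1,\dots,d).\notag
\end{gather}
As $\nabla S_0=-I$, we obtain the one-sided bounds $\nabla S_{-i}\succeq-\Lambda I$ and $\nabla S\succeq-\Lambda I$. These formulas also show that the fields used below, and their derivatives, have moments of all orders.

Now write
\[
T_i\Xi_{-i}+\alpha\Xi_i'=T_i(\Xi_{-i}+\Xi_i')+(I-P_i)\Xi_i' .
\]
The vector $\Xi_i'$ is an isotropic Gaussian, independent of $\theta$, $\eta_i$, the projections and the $\xi_j$ with $j\neq i$. It enters the inputs only through $P_i\Xi_i'$. Hence the last term has mean zero given $\cF^i_C$. Applying \eqref{eq:stein} with $\phi=T_i\zeta$, we get
\begin{align*}
\Exp\|\zeta\|^2&=\Exp\ip{\Xi_{-i}+\Xi_i'}{T_i\zeta}=-\tfrac1d\Exp\tr(T_i\nabla\zeta)=-\tfrac1d\Exp\tr(D_i\nabla\zeta)\\
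&=-\tfrac1d\Exp\tr(D_i^2\nabla S_{-i})-\alpha\Exp\tr(D_i\Sigma_i)-\Exp\ip{D_i(\Xi_i'-S_i')}{T_iS_{-i}}.
\end{align*}
The third equality holds because $\nabla\zeta$ is $\cF^i_C$-measurable. The fourth uses the product rule, the derivative formulas above and $\tr D_i=0$.

Let $\rho:=\Exp[\|D_i\|_F\|\Sigma_i\|_F]$. By \eqref{eq:info} and the bound on $C$, we have $\Exp\|D_i\|_F^2=O(\epsilon^{90}d)$. With \eqref{eq:pin}, this gives $\rho=O(\epsilon^{40})$. Since $\|D_i\|\le1$, we also have $\Exp\|D_i(\Xi_i'-S_i')\|^2=\Exp\tr(D_i^2\Sigma_i)\le\rho$. Therefore
\begin{equation}\label{eq:zeta}
\Exp\|\zeta(C)\|^2\le\frac\Lambda d\Exp\|D_i\|_F^2+\rho+\sqrt{\Lambda\rho}=O(\epsilon^{17}).
\end{equation}

\paragraph{STEP 5.} We deduce \eqref{eq:share} and \eqref{eq:fine}. Expand $V_i'$ using the formula for $T_i^2$ in \eqref{eq:T}, and substitute $D_iS_{-i}=\zeta-\alpha S_i'$. At every time $t$,
\[
V_i'=\alpha\beta\|S_{-i}\|^2-\alpha^2\|S_i'\|^2-\alpha(\alpha-\beta)\ip{S_{-i}}{S_i'}+\ip{\zeta}{(\alpha-\beta)S_{-i}+2\alpha S_i'}.
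\]
The third term is $\approx0$ by \eqref{eq:orth}. By Cauchy--Schwarz, Doob's inequality and \eqref{eq:zeta}, the expected maximum of the absolute value of the fourth is $O(\sqrt{\epsilon^{17}\Lambda})=O(\epsilon^6)$.

The same computation applies to $V_i$. There $\zeta$ is replaced by $\Exp[T_i\Xi_{-i}+\alpha\Xi_i\mid\cF_t]=\Exp[\zeta(C)\mid\cF_t]$, which satisfies \eqref{eq:zeta} by Jensen's inequality. Thus
\[
V_i'\approx\alpha\beta\|S_{-i}\|^2-\alpha^2\|S_i'\|^2,\qquad V_i\approx\alpha\beta\|S_{-i}\|^2-\alpha^2\|S_i\|^2 .
\]
Subtracting gives \eqref{eq:fine}. Inserting $\|S_{-i}\|^2\approx F-\|S_i\|^2$ into the second relation gives \eqref{eq:share}.

\paragraph{STEP 6.} It remains to prove \eqref{eq:out}, a pathwise form of the van Trees inequality. Let $v:=\hat x-\theta$ and $\psi:=\ip{S(C)}{v}-1$. For $\cF_C$-measurable $\phi$, identity \eqref{eq:stein} reads $\Exp\ip{S(C)}{\phi}=-\frac1d\Exp\dv\phi$. Taking $\phi=v$ gives $\Exp\psi=0$. Taking $\phi=\psi v$, whose divergence is $-d\psi+v^\top\nabla S(C)\,v-(\psi+1)$, gives
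\[
\Exp\psi^2=\frac{1-\Exp[v^\top\nabla S(C)\,v]}{d}\le\frac{1+\Lambda\Exp\|v\|^2}{d}=O(\Lambda/d).
\]
Hence $\psi\approx0$. \qed

\section{Proof of the Main Result}\label{sec:proof}

Two more lemmas are needed. The first checks that the hard instance is admissible. The second divides a run into windows, in each of which $F$ grows by a factor $1+\Theta(\gamma)$.

\subsection{Admissibility}

\begin{lemma}[Admissibility]\label{lem:adm}
There is an event $\mathcal E$ of probability at least $0.99$ on which the instance \eqref{eq:instance} is admissible and $\|x_*-\theta\|\le2\epsilon$.
\end{lemma}

\begin{proof}
Realize $P_i$ as the projection onto the row space of a standard Gaussian $m\times d$ matrix $G_i$. Stack these matrices into $G$, which has $nm=(1+\gamma)d$ rows. By \cite[Theorem II.13]{ds}, with probability at least $1-2e^{-a^2/2}$ all singular values of $G$ are within $\sqrt d+a$ of $\sqrt{nm}$. For $a=\gamma\sqrt d/8$, they then lie in $[\gamma\sqrt d/3,\,3\sqrt d]$. Since $P_i\succeq G_i^\top G_i/\|G\|^2$, it follows that
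\[
\nabla^2f=\frac1n\sum_iP_i\succeq\frac{\gamma^2}{81n}I\succeq\frac1\kappa I .
\]
Let $\mathcal E$ be the event that this holds, that $\|\theta\|\le3/2$, and that $\|\xi_i\|\le2$ for all $i$. It fails with probability at most $2e^{-\gamma^2d/128}+(n+1)e^{-d/8}\le0.01$. On $\mathcal E$ we have $\|x_*-\theta\|\le\kappa\|\nabla f(\theta)\|\le2\kappa\sigma\le2\epsilon$. Hence $\|x_*\|\le2$, and $\|\nabla f_i(0)\|=\|b_i\|\le2$.
\end{proof}

\subsection{Windows}

Take a protocol that solves \eqref{eq:main} at cost $C\le\epsilon^{90}d^2$. Pad its runs to length $C$ by letting the last speaker write zeros. Project its output onto the ball of radius $2$, which does not increase the error. By Lemma~\ref{lem:adm} and averaging, we can fix the seed so that, with probability at least $0.66$,
\begin{equation}\label{eq:success}
\mathcal E\text{ holds}\qquad\text{and}\qquad\|\hat x-\theta\|\le2\sqrt\epsilon+2\epsilon\le2.5\sqrt\epsilon .
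\end{equation}
Lemma~\ref{lem:main} applies to the resulting deterministic protocol.

Let $B:=10^6$. Since $A$ is large, $B\gamma\le1$. Define
\[
K:=\left\lfloor\frac{\log(1/\epsilon)}{2B\gamma}\right\rfloor,\qquad\delta:=\frac1{10nK},\qquad u_k:=(1+B\gamma)^k,\qquad\ell_k:=u_k/\gamma .
\]
Then $1\le u_{k-1}\le u_k\le2u_{k-1}$ and $\ell_k-\ell_{k-1}=Bu_{k-1}$. The bounds on $\gamma$ give
\begin{equation}\label{eq:K}
1\le K\le1/\epsilon,\qquad \ell_K\le\frac{\epsilon^{-1/2}}{\gamma}\le\frac1{9\epsilon},\qquad nK=\Omega\left(\sqrt{n\kappa}\log(1/\epsilon)\right).
\end{equation}
For $k=0,\dots,K$, let $\tau_k$ be the first time at which $F\ge\ell_k$, or $C$ if there is none. These times do not depend on the $s_i$, so we may choose the $s_i$ as in Section~\ref{sec:lemma} for $\mathcal T=\{\tau_0,\dots,\tau_K,C\}$. The $k$th \emph{window} consists of the steps $\tau_{k-1}+1,\dots,\tau_k$. Its increments are
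\[
a_{ik}:=S_{-i}(\tau_k)-S_{-i}(\tau_{k-1}),\qquad c_{ik}:=S_i'(\tau_k)-S_i'(\tau_{k-1}).
\]

\begin{lemma}[Windows]\label{lem:win}
There is an event $\cG\subseteq\mathcal E$ with $\Prob(\cG)\ge1/2$ on which:
\begin{enumerate}
\item[(a)] relations \eqref{eq:add}, \eqref{eq:share}, \eqref{eq:out} and \eqref{eq:fine} hold at all times with error at most $\delta$;
\item[(b)] $|\ip{a_{ik}}{c_{ik}}|\le\delta$ and $|\ip{c_{ik}}{S_i'(\tau_l)}|\le\delta$ for all $i$ and all $0\le l<k\le K$;
\item[(c)] $\ell_k\le F(\tau_k)\le\ell_k+9u_k$ for all $0\le k\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the inner products in (b) are $\approx0$. Let $\tau\le\tau'$ belong to $\mathcal T$. By Step 1, the variable $\ip{S_i'(\tau)}{S_{-i}(\tau')}$ is obtained from $\ip{\Xi_i'}{\Xi_{-i}}$ by taking the conditional expectation given $(\cF^i_\tau,\Xi_{-i})$, and then given $\cF^i_{\tau'}$. Its $L^2$ norm is therefore at most $\Lambda/\sqrt d$. The same holds for $\ip{S_i'(\tau')}{S_{-i}(\tau)}$, by conditioning first on $(\cF^i_\tau,\Xi_i')$. Expanding the product gives $\ip{a_{ik}}{c_{ik}}\approx0$.

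Given $\cF^i_{\tau_{k-1}}$, the increment $c_{ik}$ has mean zero and covariance at most $\Sigma_i(\tau_{k-1})$. So, by \eqref{eq:pin},
\[
\Exp|\ip{c_{ik}}{S_i'(\tau_l)}|\le\Exp\left[\|\Sigma_i(\tau_{k-1})\|_F^{1/2}\,\|S_i'(\tau_l)\|\right]=O\left((\epsilon^{-9}/d)^{1/4}\Lambda^{1/2}\right)=O(\epsilon^6).
\]

Altogether, (a) and (b) consist of $O(nK^2)$ relations. By Markov's inequality, some of them fails with probability at most $O(nK^2\epsilon^6/\delta)=O(\epsilon)$. Let $\cG$ be the event that (a), (b) and \eqref{eq:success} hold. Then $\Prob(\cG)\ge1/2$.

We prove (c) on $\cG$. By \eqref{eq:out} and \eqref{eq:success}, $F(C)\ge(1-\delta)^2/(6.25\epsilon)\ge\ell_K$, so every level is reached. Also $F(0)\le1+\delta<\ell_0$. Summing \eqref{eq:share} over $i$ and using \eqref{eq:add}, we get
\begin{equation}\label{eq:budget}
\sum_{i=1}^nV_i/\alpha\le1+\gamma F+(n+1)\delta\qquad\text{at all times.}
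\end{equation}
Suppose that machine $j$ writes bit number $\tau_k$, and let $\Delta$ denote the change at this step. Only $S_j$ changes. So \eqref{eq:add}, \eqref{eq:share} and $V_j(\tau_k)\ge0$ give
\[
\Delta F\le\Delta\|S_j\|^2+2\delta\le\beta\,\Delta F+V_j(\tau_k-1)/\alpha+4\delta .
\]
As $F(\tau_k-1)<\ell_k$, inequality \eqref{eq:budget} yields $\alpha\,\Delta F\le2+u_k\le3u_k$. Hence $\Delta F\le9u_k$.
\end{proof}

By (c), on $\cG$ we have
\begin{equation}\label{eq:growth}
F(\tau_k)\le2\ell_k,\qquad F(\tau_k)-F(\tau_{k-1})\ge(B-9)u_k/2 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Part (ii).} Consider a run in $\cG$. If machine $i$ is silent in the $k$th window, then $S_i$ does not change there. By \eqref{eq:share}, \eqref{eq:growth} and $\beta\ge1/n$,
\[
V_i(\tau_k)/\alpha\ge\beta\left(F(\tau_k)-F(\tau_{k-1})\right)-2\delta>8u_k/n .
\]
On the other hand, \eqref{eq:budget} and \eqref{eq:growth} give $\sum_iV_i(\tau_k)/\alpha\le4u_k$. So more than $n/2$ machines speak in each window, and the speaker changes at least $K\lfloor n/2\rfloor$ times. Now apply \eqref{eq:K}.

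\paragraph{Part (i).} If $C>\epsilon^{90}d^2$, then $C>\epsilon^{-10}d$ and the claim follows from \eqref{eq:regime}. Otherwise we are in the setting of Lemma~\ref{lem:win}. We show that the matrices $D_i(C)$ have total squared norm $\Omega(nK)$ in expectation, and compare this with \eqref{eq:info}.

Define the nonnegative variables
\[
Y_{ik}:=V_i(\tau_k)+V_i'(\tau_k)+\Exp[\|r_i(\tau_k)\|^2\mid\cF^i_C].
\]
The event $\cG_k:=\{F(\tau_k)\le2\ell_k\}$ belongs to $\cF_{\tau_k}$ and contains $\cG$. Relations \eqref{eq:add} and \eqref{eq:share} give
\[
\sum_i\Exp[1_{\cG_k}V_i(\tau_k)]\le1+2u_k+O(n\epsilon^6).
\]
By Jensen's inequality, $\Exp[\|S_i'(\tau_k)\|^2\mid\cF_{\tau_k}]\ge\|S_i(\tau_k)\|^2$. So \eqref{eq:fine} gives the same bound for $V_i'(\tau_k)$. The third term of $Y_{ik}$ has the same expectation on $\cG_k$ as the second. Therefore $\sum_i\Exp[1_{\cG}Y_{ik}]\le12u_k$.

Call a pair $(i,k)$ with $k\ge1$ \emph{good} if $\cG$ holds and $Y_{i,k-1}+Y_{ik}\le100u_k/n$. By Markov's inequality,
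\begin{equation}\label{eq:count}
\Exp[\text{number of good pairs}]\ge nK\,\Prob(\cG)-0.24\,nK\ge nK/4 .
\end{equation}

Fix a good pair. Abbreviate $\omega=u_k/n$, $a=a_{ik}$, $c=c_{ik}$, $T=T_i$ and $D=D_i(C)$, and let $\bar\Exp$ denote expectation given $\cF^i_C$. Note that $6\delta\le\omega$.

First, $c$ is long. By \eqref{eq:share} and \eqref{eq:fine}, on $\cG$ we have $\big|\|S_i'\|^2-\beta F\big|\le9(V_i+V_i')+2\delta$ at all times. Together with Lemma~\ref{lem:win}(b) and \eqref{eq:growth}, this gives
\begin{equation}\label{eq:long}
\|c\|^2\ge\|S_i'(\tau_k)\|^2-\|S_i'(\tau_{k-1})\|^2-2\delta\ge\left(\frac{B-9}2-901\right)\omega\ge500^2\omega .
\end{equation}

Second, $Tc$ is nearly determined by $\cF_C^i$. Let $q:=r_i(\tau_k)-r_i(\tau_{k-1})=Ta+\alpha c$. Since the pair is good, $\bar\Exp\|q\|^2\le200\omega$. Applying $T$ to $q$ and using \eqref{eq:T}, we find
\[
Tc=v+\alpha^{-1}\left(T-(\alpha-\beta)I\right)q,\qquad\text{where}\quad v:=(\alpha-\beta)c-\beta a .
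\]
The matrix $T-(\alpha-\beta)I$ has eigenvalues $\beta$ and $-\alpha$, so $\bar\Exp\|Tc-v\|^2\le1800\omega$. The vectors $a$, $c$ and $v$ are $\cF^i_C$-measurable, and $\bar\Exp[Tc]=Dc$. Hence
\[
\|Dc-v\|\le43\sqrt\omega,\qquad\bar\Exp\|Tc-Dc\|^2\le1800\omega .
\]
Using \eqref{eq:T} once more, together with $|\ip ac|\le\delta$, we obtain
\begin{align*}
\|Dc\|^2&\ge\bar\Exp\|Tc\|^2-1800\omega\\
&=\alpha\beta\|c\|^2+(\alpha-\beta)\ip c{Dc}-1800\omega\\
&\ge\left(\alpha\beta+(\alpha-\beta)^2\right)\|c\|^2-43\sqrt\omega\,\|c\|-1801\omega\;\ge\;\tfrac18\|c\|^2 .
\end{align*}
The last inequality follows from $\alpha\beta+(\alpha-\beta)^2=1-3\alpha\beta\ge1/4$ and \eqref{eq:long}.

Third, different windows give different directions. Fix $i$, and consider the unit vectors $\hat c_k:=c_{ik}/\|c_{ik}\|$ for the good pairs $(i,k)$. By Lemma~\ref{lem:win}(b) and \eqref{eq:long}, their pairwise inner products are at most $2n\delta\le1/K$ in absolute value. Their Gram matrix thus has norm at most $2$, and so $\sum_k\hat c_k\hat c_k^\top\preceq2I$. Consequently
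\[
\tfrac18\,\#\{k:(i,k)\text{ is good}\}\le\sum_k\|D_i(C)\hat c_k\|^2\le2\|D_i(C)\|_F^2 .
\]
Sum over $i$ and take expectations. By \eqref{eq:count} and \eqref{eq:info}, we get $nK=O(C/d)$. In view of \eqref{eq:K}, this proves (i).

\paragraph{Part (iii).} We adapt the Lyapunov argument of \cite{loopless,adiana}. Write $\bar f:=f-f(x_*)$ and $\mathcal B_v:=f(v)-f(x)-\ip{\nabla f(x)}{v-x}$, and set
\[
\mathcal B:=\mathcal B_w+\mathcal B_y,\qquad H:=\frac1n\sum_j\|\nabla f_j(w)-h_j\|^2 .
\]
A superscript $+$ marks values after the step, and expectations are conditional on the past. Smoothness and convexity give $\frac1n\sum_j\|\nabla f_j(v)-\nabla f_j(x)\|^2\le2\mathcal B_v$. With \eqref{eq:quant}, this yields $\Exp g=\nabla f(x)$ and
\begin{equation}\label{eq:var}
\Exp\|g-\nabla f(x)\|^2\le5\mathcal B+3H+\epsilon^4,\qquad n\,\Exp H^+\le(n-\tfrac34)H+\tfrac12\mathcal B+\epsilon^4 .
\end{equation}
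For the second bound, note that after a refresh the mean of $H^+$ is at most $\frac3{16}(2\mathcal B+H)+\epsilon^4$.

Smoothness and Young's inequality give
\[
f(y^+)\le f(x)+\lambda\left(\ip g{z^+-z}+\tfrac{25\lambda}2\|z^+-z\|^2\right)+\tfrac1{48}\|g-\nabla f(x)\|^2 .
\]
The point $z^+$ minimizes $v\mapsto\ip g{v-z}+\frac\mu2\|v-x\|^2+\frac{25\lambda}2\|v-z\|^2$. So the expression in parentheses is at most
\[
\ip g{x_*-z}+\tfrac\mu2\|x_*-x\|^2+\tfrac{25\lambda}2\|z-x_*\|^2-\tfrac{25\lambda+\mu}2\|z^+-x_*\|^2 .
\]
Take expectations, and substitute $\lambda(x_*-z)=\lambda(x_*-x)+\frac12(w-x)+(\frac12-\lambda)(y-x)$. Strong convexity, $\lambda\le1/4$ and \eqref{eq:var} give
\[
\Exp\left[\bar f(y^+)+\tfrac{\lambda(25\lambda+\mu)}2\|z^+-x_*\|^2\right]\le\tfrac12\bar f(w)+(\tfrac12-\lambda)\bar f(y)+\tfrac{25\lambda^2}2\|z-x_*\|^2-\tfrac18\mathcal B+\tfrac1{16}H+\tfrac{\epsilon^4}{48}.
\]
Combine this with the second bound in \eqref{eq:var} and with $n\,\Exp\bar f(w^+)=(n-1)\bar f(w)+\bar f(y)$. The function
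\[
\Psi:=\bar f(y)+\tfrac{n(1+\lambda)}2\bar f(w)+\tfrac{\lambda(25\lambda+\mu)}2\|z-x_*\|^2+\tfrac n4H
\]
then satisfies
\[
\Exp\Psi^+\le\left(1-\min\left\{\frac\lambda{2n},\frac\mu{25\lambda+\mu}\right\}\right)\Psi+\epsilon^4\le\left(1-\frac1{8\sqrt{n\kappa}}\right)\Psi+\epsilon^4 .
\]
Initially $\Psi=O(n)$. After $N=O(\sqrt{n\kappa}\log(1/\epsilon))$ steps, the total expectation of $\Psi$ is at most $9\epsilon^3$. Hence $\Exp\|y-x_*\|^2\le18\epsilon^2$, and the accuracy in \eqref{eq:goal} is missed with probability $O(\epsilon)$.

Since $\Exp\Psi=O(n)$ at every step, each vector that is rounded has mean squared norm $O(n\kappa)$. Its encoding thus has mean length $O(d+\log(1/\epsilon))=O(d)$. On average two vectors are written per step, so the expected number of bits is $O(dN)$. Stopping at ten times this bound adds at most $1/10$ to the probability of failure. \qed

\end{document}
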